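\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Gtwo}{\mathrm{G}_2}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bd}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\hM}{\widehat{M}}
\newcommand{\tM}{\widetilde{M}}
\theoremstyle{plain}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}

\begin{document}

\title[Resolutions of $\Gtwo$-calibrated orbifolds]{Every compact $\Gtwo$-calibrated orbifold\\ has a closed $\Gtwo$ resolution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every compact $7$-orbifold with a closed $\Gtwo$-structure has a closed $\Gtwo$ resolution, with no assumption on the isotropy groups or on the singular locus. The resolution has the same fundamental group as the orbifold, and it can be chosen to admit no torsion-free $\Gtwo$-structure. We also show that a neighbourhood of the singular locus can be replaced so as to give a compact $\Gtwo$-calibrated manifold with the same $\pi_1$, $b_1$ and $b_2$ as the orbifold and with $b_3$ larger by one, which is formal whenever the orbifold is.
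\end{abstract}

\maketitle

\section{Introduction}

A $\Gtwo$-structure on a $7$-manifold is given by a $3$-form $\varphi$ modelled at each point on the form that encodes the product of the octonions. It is \emph{closed}, or \emph{calibrated}, if $d\varphi=0$. It is \emph{torsion-free} if $\varphi$ is also coclosed, and then the holonomy of the induced metric lies in $\Gtwo$ \cite{FG}. Every compact spin $7$-manifold has a coclosed $\Gtwo$-structure \cite{CN}. Much less is known about closed ones, and their existence is open even on $S^7$ (see \cite{FF}).

A main source of compact examples is the resolution of orbifolds. Joyce \cite{Joyce} obtained metrics with holonomy $\Gtwo$ from flat orbifolds whose singularities have suitable local resolutions. Joyce and Karigiannis \cite{JK} treated torsion-free orbifolds with isotropy $\Z_2$ whose singular locus carries a nowhere vanishing harmonic $1$-form.

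Fern\'andez, Fino, Kovalev and Mu\~noz \cite{FFKM} brought this method to closed $\Gtwo$-structures. They resolved one quotient of a nilmanifold by $\Z_2$, singular along sixteen $3$-tori. The result is a formal $\Gtwo$-calibrated manifold with $\pi_1=\Z$ and $(b_1,b_2,b_3)=(1,18,56)$ which has no torsion-free $\Gtwo$-structure. Mart\'in-Merch\'an \cite{MM1} extended their resolution theorem to all quotients by an involution whose fixed locus carries a nowhere vanishing closed $1$-form, and gave an equivariant version in \cite{MM2}. This hypothesis forces each component of the fixed locus to fibre over the circle. To our knowledge, no published result covers general singular loci or general finite subgroups of $\Gtwo$.

In this paper we remove all such hypotheses. We prove that \emph{every compact orbifold with a closed $\Gtwo$ form has a closed $\Gtwo$ resolution} in the sense of \cite{FFKM}, with the same fundamental group (Theorem~\ref{th:resolution}). The other properties of the example in \cite{FFKM} also have general versions. One can exclude torsion-free $\Gtwo$-structures (Proposition~\ref{prop:notorfree}). If one only asks to replace a connected neighbourhood of the singular locus, one can preserve $\pi_1$, $b_1$, $b_2$ and formality, raising $b_3$ by exactly one (Theorem~\ref{th:formal}). For the orbifold of \cite{FFKM} this gives Betti numbers $(1,2,9)$ (Corollary~\ref{cor:example}).

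We do not use hyperk\"ahler models of the singularities. We first resolve them topologically, following the simplex by simplex method of Kato \cite{Kato}, and then extend the closed $\Gtwo$ form across the new region (Theorem~\ref{th:extension}). This requires a connected sum with the $S^3$-bundle
\[
W=S(\Lambda^2_+S^4\oplus\R)\longrightarrow S^4 .
\]
Thus our resolutions are not minimal. We do not know whether this summand can be avoided, and our method does not decide the case of $S^7$.

The extension theorem follows the plan used for contact structures in \cite{BEM}: the problem is reduced to standard defects, which are then absorbed by one special region. The summand $W$ plays a role like that of $S^1\times S^2$ for Lagrangian embeddings in \cite{EEMS}. We also use the $h$-principle for closed definite $3$-forms in dimension six \cite{Don,May}, a variant of Wilson's plug \cite{Wilson}, and the invariant forms on $S^2\times S^3$ that appear in \cite{FH}. Closed $\Gtwo$ forms built from the tautological form of a twistor space occur in \cite{BS,Ball}.

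\section{Orbifolds and semi-positive forms}

Let $\hM$ be a $7$-orbifold with singular locus $S$ and an orbifold closed $\Gtwo$ form $\widehat\varphi$. The following notion is taken from \cite{FFKM}.

\begin{definition}\label{def:resolution}
A \emph{closed $\Gtwo$ resolution} is a smooth manifold $\tM$ with a closed $\Gtwo$ form $\widetilde\varphi$ and a continuous map $\pi\colon\tM\to\hM$ with two properties. The complement of $E=\pi^{-1}(S)$ is dense and is mapped diffeomorphically onto $\hM-S$. Moreover $\widetilde\varphi=\pi^*\widehat\varphi$ outside a small neighbourhood of $E$.
\end{definition}

On $\R^3\times\R^4$ we use coordinates $(t,y)$ and put $r=|t|$ and $x=t/r$. Let $\sigma_0$ be the area form of the sphere $S^2\ni x$, and set
\begin{gather*}
\omega_1=dy^{01}+dy^{23},\qquad \omega_2=dy^{02}+dy^{31},\qquad \omega_3=dy^{03}+dy^{12},\\
\varphi_\lambda=\textstyle\sum_i dt_i\wedge\omega_i-\lambda\,dt_{123}.
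\end{gather*}
This is a $\Gtwo$ form for $\lambda>0$ and is of split type for $\lambda<0$. By a \emph{flat} $4$-manifold $X$ we mean one glued from open subsets of $\R^4$ by maps preserving the $\omega_i$. For a function $\lambda$ on $X$ we put
\[
\Psi_\lambda=d\big(\la t,\omega\ra-\tfrac13\lambda r^3\sigma_0\big).
\]
This form is smooth on $\R^3\times X$ and equals $\varphi_\lambda$ along the \emph{core} $\{t=0\}$.

We call a $3$-form on a $7$-dimensional vector space $T$ \emph{degenerate} if it is equivalent to $\varphi_0$. It then determines a $3$-plane $V$, the radical of its associated bilinear form. For $\varphi_0$ this is $\R^3$, and we orient it by $-dt_{123}$. All triples of $2$-forms on $\R^4$ that are definite for the wedge product are equivalent under $\GL(3)\times\GL(4)$. Hence
\begin{equation}\label{eq:degenerate}
\textstyle\sum_i\theta_i\wedge\eta_i+\gamma
\end{equation}
is degenerate whenever the $\theta_i$ restrict to a basis of $V^*$, the $\eta_i$ are a definite triple on $T/V$, and $\gamma\in\Lambda^3(T/V)^*$. Indeed, $\gamma$ can be absorbed in the $\theta_i$. A differential form is \emph{semi-positive} if at each point it is either a $\Gtwo$ form or degenerate.

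\begin{lemma}\label{lem:perturb}
Let $\psi$ and $\zeta$ be $3$-forms near a compact set $K$.
\begin{enumerate}
\item[(a)] If $\psi$ is semi-positive and $\zeta|_V>0$ at its degenerate points, then $\psi+\e\zeta$ is a $\Gtwo$ form on $K$ for small $\e>0$.
\item[(b)] If $\psi$ is degenerate and $\zeta|_V\ge c|\zeta|^2$ with $c>0$, then for small $\e>0$ the form $\psi+\e\zeta$ is semi-positive on $K$, and degenerate only where $\zeta=0$. The bound on $\e$ depends only on $\psi$, $c$ and $\sup|\zeta|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Applied to $\varphi_0$, the infinitesimal shears of $t$ by $y$ and of $y$ by $t$, together with $\mathfrak{gl}(3)\oplus\mathfrak{gl}(4)$, produce every component of a $3$-form except $dt_{123}$. So $(A,\lambda)\mapsto A^*\varphi_\lambda$ is a submersion at $(\mathrm{id},0)$. The degenerate forms therefore make up a smooth hypersurface. It has a local defining function $\Lambda$ which is positive exactly on the $\Gtwo$ forms, and $d\Lambda(\zeta)$ is a positive multiple of $\zeta|_V$. Both claims follow from Taylor's formula.
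\end{proof}

We recall one more fact \cite[\S2.1]{Don}. A $3$-form $\rho$ on an oriented $6$-dimensional space $H$ is \emph{definite} if it is equivalent to $\mathrm{Re}(dz_1\wedge dz_2\wedge dz_3)$, and then it defines a complex structure $I_\rho$. The form $\varphi=\rho+ds\wedge\omega$ on $\R\oplus H$ is a $\Gtwo$ form with the corresponding orientation if and only if $\rho$ is definite and $\omega$ tames $I_\rho$.

Let $\theta=\frac i2\nu\wedge\bar\nu$ for a non-zero $(1,0)$-form $\nu$. The kernel of $\mu=ds\wedge\theta$ is coassociative, and $\varphi+u\mu$ is a $\Gtwo$ form for all $u\ge0$. As $\Gtwo$ is transitive on coassociative planes, there is a basis in which
\begin{equation}\label{eq:mu}
\varphi=\varphi_1,\qquad \mu=-k\,dt_{123},\qquad k>0 .
\end{equation}

\section{Closed $3$-forms associated with a flow}

Let $\xi$ be a nowhere vanishing vector field on an oriented $5$-manifold $Y$, and let $g$ be a metric on $Q=TY/\R\xi$. Let $Z\to Y$ be the bundle of self-dual $2$-forms of norm $\sqrt2$ on $Q$, and let $\tau$ be the tautological $2$-form on $Z$. A local frame $B_1,B_2,B_3$ identifies $Z$ with $Y\times S^2$ and $\tau$ with $\la x,B\ra$.

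A \emph{coupling form} is a $2$-form $\sigma$ on $Z$ that is locally $\sigma_0+d\la x,A\ra$, for an $\R^3$-valued $1$-form $A$ on $Y$. Coupling forms are closed. They come from connections, so they can be patched by partitions of unity on $Y$.

Define the \emph{rate}
\[
\varrho(g)=\min\tfrac12\big((L_\xi g)(v,v)+(L_\xi g)(w,w)\big),
\]
where the minimum is over orthonormal pairs $v,w$ in a fibre of $Q$. Note that $\varrho(e^ug)=\varrho(g)+\xi u$. We say that $(\xi,g)$ is \emph{expanding} if $\varrho(g)>0$.

\begin{lemma}\label{lem:flow}
If $(\xi,g)$ is expanding, then $d\tau$ is degenerate, and $V$ is the preimage of $\R\xi$. If moreover $\xi b\ge c|db|^2$ for a function $b$ on $Y$, then over any compact set and for small $\e>0$ the closed form
\begin{equation}\label{eq:ansatz}
d(\tau-\e\,b\,\sigma)
\end{equation}
is semi-positive, and degenerate only where $db=0$.
\end{lemma}

\begin{proof}
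Choose a $1$-form $\theta$ with $\theta(\xi)=1$. At $x=(0,0,1)$,
\[
d\tau=dx_1\wedge B_1+dx_2\wedge B_2+\theta\wedge L_\xi B_3\mod\Lambda^3Q^* .
\]
Write $B_3=g(I\cdot,\cdot)$. Differentiating $g(Iv,Iv)=g(v,v)$ gives
\[
(L_\xi B_3)(v,Iv)=\tfrac12\big((L_\xi g)(v,v)+(L_\xi g)(Iv,Iv)\big)>0 .
\]
So $(B_1,B_2,L_\xi B_3)$ is a definite triple, and $d\tau$ has the form \eqref{eq:degenerate}. The restriction of $-db\wedge\sigma$ to $V$ is a positive multiple of $\xi b$. Now apply Lemma~\ref{lem:perturb}(b).
\end{proof}

The basic example is $Y=X\times(0,\infty)$ with $X$ flat, $\xi=r\bd_r$, $g=r\,g_X$ and $\sigma=\sigma_0$. We call these data \emph{standard}. Then $Z=(\R^3-0)\times X$, and $d(\tau-\frac13\lambda r^3\sigma)=\Psi_\lambda$ extends over the core.

\begin{lemma}\label{lem:conformal}
Let $\xi$ be a vector field on $X\times(0,\infty)$ such that $\xi\log r$ is bounded and $\xi=r\bd_r$ outside $X'\times(0,\infty)$, with $X'$ compact. Allow $\xi$ to have an isolated zero $p$. Suppose that $\varrho(g)$ has a positive lower bound outside a compact set $K\not\ni p$. Suppose also that some function $b$ satisfies $\xi b\ge0$ everywhere and $\xi b>0$ on $K$. Then $(\xi,e^ug)$ is expanding for some compactly supported $u$ which is constant near $p$.
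\end{lemma}

\begin{proof}
Take $u=C\chi_1(y)\chi_2(\log r)\arctan b$, where the cut-off functions equal $1$ on $K$ and $\chi_1=1$ on $X'$. Then $\xi\chi_1=0$. Choose $C$ so large that the new rate is positive on $K$. The only negative contribution to $\xi u$ comes from $\chi_2'$, and it is as small as we wish if $\chi_2$ varies slowly. Finally, cutting off $u-u(p)$ in a ball of radius $\delta$ about $p$ changes $\xi u$ by $O(\delta)$.
\end{proof}

\section{Local model around a saddle point}\label{sec:model}

On $(\R\times\mathbb H)-0$, with coordinates $(s,y)$ and $m=|y|^2$, consider the source and the saddle
\[
\xi_+=s\bd_s+y\bd_y,\quad b_+=m+s^2;\qquad
\xi_-=-\tfrac12s\bd_s+y\bd_y,\quad b_-=m-s^2 .
\]
Write $\xi_\pm=\kappa s\bd_s+y\bd_y$ and give $Q\cong\xi_\pm^\perp$ the Euclidean metric. Then $L_\xi g$ is the restriction of $2(\kappa\,ds^2+|dy|^2)$, so both pairs are expanding. Also $\xi_\pm b_\pm>0$. For a dilation invariant coupling form and small $\e$, the forms $\Phi_\pm=d(\tau-\e b_\pm\sigma)$ are therefore homogeneous closed $\Gtwo$ forms.

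\begin{proposition}\label{prop:saddle}
For a suitable such coupling form and all small $\e$, there is a closed $\Gtwo$ form on $\Lambda^2_+S^4$ which, outside a compact set, is isomorphic to $\Phi_-$ over $\{s^2+m\ge1\}$. By homogeneity, $1$ may be replaced by any positive number.
\end{proposition}

\begin{proof}
\emph{The source.} Here $Z$ is $\Lambda^2_+S^4$ minus the zero section, $\tau$ is the tautological form, and $\mathsf r=b_+$ is the radial function of the fibres. The form $d\tau$ is degenerate along the zero section too, with $V$ vertical. Choose $j$ with $j'>0$ on $(0,\infty)$, $j=\mathsf r^3$ near $0$ and $j=\mathsf r$ for large $\mathsf r$. By Lemma~\ref{lem:perturb}(a), $d(\tau-\e j(\mathsf r)\sigma)$ is a smooth closed $\Gtwo$ form on $\Lambda^2_+S^4$ for small $\e$. It equals $\Phi_+$ near infinity.

Suppose now that $\Phi_u$, $u\in[0,1]$, is a smooth family of closed $\Gtwo$ forms of weight $2$ under dilations. Each has the homogeneous primitive $\beta_u=\frac12\iota_{s\bd_s+y\bd_y}\Phi_u$. If $u$ is a slowly varying function of $\log(s^2+m)$, then $d\beta_u$ is a $\Gtwo$ form. So it suffices to join $\Phi_+$ by such a family to a form isomorphic to $\Phi_-$.

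\emph{Invariant forms.} Off the axis $\{m=0\}$ write $y=\sqrt m\,q$, and let $e=dq\,q^{-1}\in\Omega^1(S^3,\mathrm{Im}\,\mathbb H)$. The two orientations of $Q$ are exchanged by $s\mapsto-s$, so we may use the frame
\[
B_i=\alpha\wedge e^i+m\,e^{jk},\qquad
\alpha=\frac{\frac12\kappa s\,dm-m\,ds}{\sqrt{\kappa^2s^2+m}},
\]
with $(i,j,k)$ cyclic. On $S^3\times S^2$ put $x'=q^{-1}xq$, and let $\sigma_1,\sigma_2$ be the area forms in $x$ and $x'$. Set
\[
\eta=\la x,e\ra,\quad H=\textstyle\sum x_ie^{jk},\quad
\omega_0=\tfrac12(\sigma_1+\sigma_2),\quad \Theta=2\omega_0-4H .
\]
At $x=(1,0,0)$ put $f^a=dx_a$, $h^2=f^2-2e^3$ and $h^3=f^3+2e^2$. Using $de^i=2e^{jk}$ one finds
\begin{gather*}
\sigma_1=f^{23},\quad\sigma_2=h^{23},\quad
\Theta=f^2\wedge h^3+h^2\wedge f^3,\\
d\eta=\tfrac12(\sigma_2-\sigma_1),\quad
d\Theta=2\eta\wedge\Theta',\quad \Theta'=f^2\wedge h^2+f^3\wedge h^3 .
\end{gather*}
We have $\Theta^2=\Theta'^2=-2\sigma_1\wedge\sigma_2$, and the other products among $\sigma_1,\sigma_2,\Theta,\Theta'$ vanish.

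For a $1$-form $\gamma$ and a function $z$ on the half-plane of $(s,m)$, put $\gamma_\pm=\gamma\pm dz$ and
\begin{align}
\Phi(\gamma,z)&=d\big(\gamma\wedge\eta-z\,\omega_0-\tfrac14m\,\Theta\big)\label{eq:invariant}\\
&=d\gamma\wedge\eta+\tfrac12\gamma_-\wedge\sigma_1-\tfrac12\gamma_+\wedge\sigma_2
-\tfrac14dm\wedge\Theta-\tfrac12m\,\eta\wedge\Theta'.\notag
\end{align}

We say that a half-axis has \emph{type $+$} if $\kappa s>0$ on it, and \emph{type $-$} otherwise. Near a half-axis of type $+$ we have $\alpha=\frac12dm+O(m)$. Since $\omega_i=\frac12dm\wedge e^i+m\,e^{jk}$, the frame $B_i$ is smooth there, and $(s,y,x)$ are smooth coordinates on $Z$. The involution $(q,x)\mapsto(q^{-1},x')$ exchanges $\sigma_1$ and $\sigma_2$, reverses $\eta$ and fixes $H$. It exchanges the two types, so near a half-axis of type $-$ the smooth coordinates are $(s,y,x')$.

We take $\sigma=\sigma_1+d(c\,\eta)$, where $c(s,m)$ is dilation invariant, equal to $0$ near the half-axis of type $+$ and to $2$ near the other one. Since $\tau=\alpha\wedge\eta+mH$, both forms $\Phi_\pm$ are of type \eqref{eq:invariant}, with
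\[
z=\e b-\tfrac12m,\qquad\gamma=\alpha+(c-1)\e\,db .
\]
Near the half-axis of type $\pm$, the form $\gamma_\pm$ is divisible by $m$.

\emph{Positivity.} For $m>0$, the expression \eqref{eq:invariant} is a multiple of $ds\wedge dm\wedge\eta$ plus a triple of $2$-forms. Up to sign, the Gram matrix of this triple is
\[
\tfrac12\gamma_+\gamma_-+\tfrac18dm^2+\tfrac12m^2\eta^2 .
\]
When it is definite, the orientation that the triple defines is a fixed sign times $dm\wedge\gamma\wedge\eta$, as one sees by projecting to the span of $\sigma_1-\sigma_2,\Theta,\Theta'$. The sign is fixed by the flat example, in which $m=r|y|^2$ and $\gamma=\frac12r\,d|y|^2-r^2dr$. Write $\gamma_\pm=A_\pm ds+C_\pm dm$. If $\gamma(\bd_s)<0$, we conclude that $\Phi(\gamma,z)$ is a $\Gtwo$ form exactly when
\begin{enumerate}
\item[(i)] $A_+<0$ and $A_-<0$;
\item[(ii)] $d\gamma$ is a positive multiple of $ds\wedge dm$;
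\item[(iii)] $(A_+C_--A_-C_+)^2<A_+A_-$.
\end{enumerate}
Near a half-axis of type $+$, any pair with $\gamma_+=-m\theta$ gives the smooth form
\[
\Phi(\gamma,z)=d\big(\la x,\omega\ra-\theta\wedge\la x,me\ra-(z+\tfrac12m)\sigma_1\big).
\]
On the axis this is $\la dx,\omega\ra+2\theta(\bd_s)\,ds\wedge\la x,\omega\ra-\bd_sz\,ds\wedge\sigma_1$. It is a $\Gtwo$ form exactly when $\theta(\bd_s)\,\bd_sz>0$. Type $-$ is symmetric. So on the axis the condition is
\begin{enumerate}
\item[(iv)] $A_+A_-/m>0$.
\end{enumerate}
For small $\e$, both $\Phi_+$ and $\Phi_-$ have $\gamma(\bd_s)<0$ at $s=0$. Being $\Gtwo$ forms, they satisfy (i)--(iv).

\emph{The path.} Let $D(q,x)=(xq,-x)$. It is smooth across the axis, where it reads $(y,x)\mapsto(xy,-x)$ or $(y,x')\mapsto(yx',-x')$. Substitution gives $D^*\sigma_i=-\sigma_i$, $D^*\eta=-\eta$ and $D^*H=H-\omega_0$. Hence $D^*\Theta=\Theta$ and
\[
D^*\Phi(\gamma,z)=\Phi(-\gamma,-z).
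\]
Compose $D$ with $s\mapsto-s$. This carries $\Phi_-$ to a homogeneous form which again satisfies (i)--(iv), and whose half-axes have the same types as those of $\Phi_+$. In particular it lives on the same manifold as $\Phi_+$.

For pairs $(\gamma,z)$ with these types, conditions (i), (ii) and (iv) define a convex cone. Multiplying $(\gamma,z)$ by $u\in(0,1]$ preserves (iii). Moreover (iii) holds for small $u$, uniformly on a compact family of homogeneous pairs in the cone. Indeed, its two sides scale like $u^4$ and $u^2$, and near the axis the left side is $O(m^2)$ while the right side is comparable to $m$. So we scale one pair down, interpolate linearly, and scale up to the other.
\end{proof}

We now place a saddle next to a flat core. Let $k_0$ be a radial function on $\R^4$ with a non-degenerate maximum $k_0(0)=1$, with $dk_0\neq0$ for $0<|y|<\frac12$, and with $k_0=0$ for $|y|\ge\frac12$. Put $h=1-\frac54k_0$. Let $k$ be a radial function which equals $1$ for $|y|\le\frac12$, is positive for $|y|<1$, and vanishes for $|y|\ge1$. On $\R^4\times(0,\infty)$ set
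\[
\xi_\infty=h\,r\bd_r+k\,y\bd_y,\qquad b_\infty=\tfrac13hr^3 .
\]
Then $\xi_\infty b_\infty=r^3\big(h^2+\frac13k\,y\bd_yh\big)>0$.

Choose a metric on $Q$ of weight $1$ under $r\mapsto\delta r$ which equals $r|dy|^2$ on the level sets of $r$ near $y=0$ and near $\{|y|\ge1\}$. Its rate is positive in those two regions. Multiply it by $e^{u(|y|)}$, where $u$ is non-decreasing, vanishes for $|y|\ge1$, and is steep in between. This gives an expanding metric $g_\infty$. Take a coupling form which is invariant under $r\mapsto\delta r$ and standard for $|y|\ge1$, and put
\[
\Phi_\infty=d(\tau-b_\infty\sigma).
\]
The map $r\mapsto\delta r$ pulls $\Phi_\infty$ back to $\delta\,d(\tau-\delta^2b_\infty\sigma)$. By Lemma~\ref{lem:flow}, $\Phi_\infty$ is a $\Gtwo$ form for $r\le r_0$, if $r_0$ is small.

Next we change these data for small $r$. Let $j(r)\le r^3$ equal $r^3$ near $0$ and $-r^3/4$ for $r\ge1$. We ask that its only critical point $r_*>0$ be a non-degenerate maximum with $j(r_*)<r_*^3$. The function
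\[
b_*=\tfrac13\big((1-k_0)r^3+k_0\,j(r)\big)
\]
equals $b_\infty$ for $r\ge1$ and for $|y|\ge\frac12$. Its only critical point is $p=(0,r_*)$, of index $1$. By a partition of unity, choose $\xi_*$ such that:
\begin{itemize}
\item $\xi_*b_*>0$ away from $p$;
\item $\xi_*=\xi_\infty$ for large $r$ and for $|y|\ge1$, and $\xi_*=r\bd_r$ for small $r$;
\item $\xi_*=\xi_-$ in Morse coordinates near $p$.
\end{itemize}
Patch the corresponding metrics and coupling forms, and apply Lemma~\ref{lem:conformal}. We obtain an expanding pair $(\xi_*,g_*)$ away from $p$. It agrees with $(\xi_\infty,g_\infty)$ for $r\ge R_0$, say. It is standard for small $r$ and for $|y|\ge\frac32$. Near $p$ it is the saddle, up to a constant factor in the metric.

Take the bundle $Z$ over $\{|y|\le2,\ r\le R_0\}-\{p\}$, add the core, and replace a neighbourhood of $p$ as in Proposition~\ref{prop:saddle}. Call the resulting compact manifold $\Gamma$.

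\begin{lemma}\label{lem:Gamma}
After rounding corners, $\Gamma$ is $W$ minus an open ball.
\end{lemma}

\begin{proof}
The base is isotopic to the union of a small ball about $p$ and a tube joining this ball to the core along a half-axis. So $\Gamma$ is the disc bundle of $\Lambda^2_+S^4$ with a handle $D^4\times D^3$ attached along a neighbourhood $D^4\times S^2$ of a fibre of its boundary. The map $D$ alters the framing by an element of $\pi_2(\mathrm{SO}(4))=0$. Adding a ball completes the handle to a second copy of the disc bundle, and the double of the disc bundle is $W$.
\end{proof}

\section{A closed $3$-form with standard defects}

\begin{definition}
A closed semi-positive $3$-form is \emph{admissible} if its degenerate locus is a finite disjoint union of closed connected $3$-dimensional submanifolds $P$ in the interior, each with the following properties. We have $V=TP$ along $P$. Moreover, some point of $P$ has a chart $(t,y)$ in which $P=\{y=0\}$ and the form is $\Psi_{c|y|^2}$, for some $c>0$.
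\end{definition}

\begin{lemma}\label{lem:plug}
There are $R>0$ and a non-empty open set $\Omega\subset\{|y|<R\}\subset\R^4$ with the following property. Let $f\ge0$ have compact support in $\Omega$, and let $\kappa_0>0$. For small $\e>0$ and all $\kappa\in[0,\kappa_0]$, the box $\{|t|\le R,\ |y|\le R\}$ carries an admissible form which near the boundary equals
\[
d\big(\la t,\omega\ra-\e\,(\tfrac13r^3-\kappa f)\,\sigma_0\big).
\]
\end{lemma}

\begin{proof}
\emph{The flow.} On $\R^3\times(0,\infty)$, modify $r^3/3$ on a compact set by creating two critical points, of indices $0$ and $1$. Call the new function $b$. Choose a gradient-like field $\xi'$ for $b$ which equals $r\bd_r$ outside a compact set and is linear in Morse coordinates $w$. We take its eigenvalues to be $(1,1,1,1)$ and $(-\frac12,1,1,1)$.

Embed $S^1\times\R^3$ in $\R^4$, with angle $\vartheta$, and put $\xi=\xi'+\chi\bd_\vartheta$. Here $\chi\ge0$ has compact support and equals $1$ wherever $\xi'\ne r\bd_r$. Extend $\xi$ by $r\bd_r$ and $b$ by $r^3/3$ to $\R^4\times(0,\infty)$. The linear homotopy from $\xi$ to $r\bd_r$ has no zeros. So the new bundle $Z$ is isomorphic to the standard one, by the identity outside a compact set, and we may use $\sigma_0$ as its area form along the fibres.

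The field $\xi$ has two closed orbits, a repelling one and a saddle, and $\xi b>0$ elsewhere. Near the orbits $\xi b\ge c|w|^2$, and the metric $|dw|^2$ is expanding. Lemma~\ref{lem:conformal} gives an expanding metric which is standard outside a compact set. Choose $R$ so that all the changes lie in $\{|y|<R,\ r<R\}$.

The orbits that converge to the saddle orbit fill a surface. All other orbits coming from the repelling orbit cross $\{r=R\}$, in a non-empty open set $\Omega$. Extend $f$ from $\{r=R\}$ to a function $\tilde f$ that is constant along orbits, and zero on orbits missing its support. It is smooth away from the repelling orbit, and it vanishes near the saddle orbit and for small $r$. Near the repelling orbit replace it by $\tilde f+\chi_0(|w|)(\max f-\tilde f)$, where $\chi_0$ is a non-increasing cut-off function. Then $\xi\tilde f\le0$, and $\tilde f$ is constant near both closed orbits. Put
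\[
\Xi=(b-\kappa\tilde f)\,\sigma_0 .
\]
As in Lemma~\ref{lem:flow}, $d(\tau-\e\Xi)$ is semi-positive for small $\e$, uniformly in $\kappa$. Near the core it is $\varphi_\e$. It is degenerate exactly on the two copies $P$ of $S^1\times S^2$ over the closed orbits, and $V=TP$ there.

\emph{The charts.} Before choosing $\e$, we normalize $\tau$ and $\Xi$ near one point of each $P$. Take coordinates $(t,y)$ in which the leaves of $V$ are $\{y=\mathrm{const}\}$ and $P=\{y=0\}$. Then $\tau$ involves only the differentials $dy^a$, and the $\bd_{t_i}\tau$ form a definite triple. A $C^1$-small change of the coefficients makes $\tau$ affine near the origin, and $d\tau$ remains degenerate with the same $V$. After a linear change of coordinates preserving the leaves, $d\tau=\varphi_0$ near the origin.

Subtracting a constant multiple of the old area form, we may assume that $\Xi=O(|y|^2)$ near $P$. On the leaves, $d\Xi=a(t,y)\,dt_{123}$ with $a\ge c|y|^2$. From now on $r$ and $\sigma_0$ refer to the new coordinates. The radial homotopy formula in $t$ gives
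\[
\Xi=\Xi_{\mathrm{rad}}+d_t\nu+\Xi_1,\qquad
\Xi_{\mathrm{rad}}=\Big(\int_0^ra(ux,y)\,u^2du\Big)\sigma_0 ,
\]
where $\Xi_1$ vanishes on the leaves and all the terms are $O(|y|^2)$. Let $\chi_1(r)$ increase from $0$ near the origin to $1$, and put
\[
\Xi'=\chi_1\Xi_{\mathrm{rad}}+(1-\chi_1)\tfrac c3|y|^2r^3\sigma_0+d_t(\chi_1\nu)+\chi_1\Xi_1 .
\]
On the leaves $d\Xi'\ge c|y|^2dt_{123}$. Replace $\Xi$ by $\Xi+\chi_2(y)(\Xi'-\Xi)$, where $\chi_2$ is a cut-off function equal to $1$ near $0$. The same inequality holds for the new form, and its derivative is $O(|y|)$. So Lemma~\ref{lem:perturb}(b) still applies, and $d(\tau-\e\Xi)=\Psi_{\e c|y|^2}$ near the origin.
\end{proof}

\begin{lemma}\label{lem:cell}
For each $\kappa_0>0$ there are a periodic $2$-form $G$ on $\R^7$ and a periodic family of disjoint compact convex boxes with the following property. For $0\le\kappa\le\kappa_0$, the closed form
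\[
\varphi^\kappa=\varphi_1+\kappa\,(dt_{123}+dG)
\]
is a $\Gtwo$ form outside the interiors of the boxes, and each box carries an admissible form equal to $\varphi^\kappa$ near its boundary.
\end{lemma}

\begin{proof}
Choose $f\ge0$, supported in $\Omega$, whose translates by a fine lattice in $\R^4$ add up to $1$. Take a sublattice whose translates of $\{|y|\le R+1\}$ are disjoint. Summing over its cosets gives periodic functions $f_1,\dots,f_n$ with $\sum f_j=1$.

In a large flat torus $T^3$ choose disjoint balls of radius $R+1$, with centres $p_1,\dots,p_n$. Let $g_j$ be a radial bump function of mean value $1$ on $T^3$, supported in the ball of radius $R/2$ about $p_j$. Choose $G_j$ with $dG_j=(g_j-1)dt_{123}$. Adding an exact form, we arrange that, in polar coordinates on the $i$-th ball,
\[
G_j=\big(\delta_{ij}\,l(r)-\tfrac13r^3\big)\sigma_0 .
\]
Here $l(r)$ is a positive constant $l_0$ for $r\ge R/2$.

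Put $G=\sum f_j(\nu y)G_j$ with $\nu$ small. Then
\[
\varphi^\kappa=\varphi_1+\kappa\textstyle\sum f_j(\nu y)g_j\,dt_{123}+O(\nu).
\]
The boxes are the products of the balls $\{|t-p_j|\le R\}$ with the balls of radius $R/\nu$ that carry the summands of $f_j(\nu y)$. Outside their interiors $\varphi^\kappa=\varphi_1+O(\nu)$. In the coordinates $(t,\nu y)$, near the boundary of a box,
\[
\nu^2\varphi^\kappa=d\big(\la t,\omega\ra-\nu^2(\tfrac13r^3-\kappa l_0f)\sigma_0\big).
\]
So Lemma~\ref{lem:plug} applies for small $\nu$.
\end{proof}

\begin{proposition}\label{prop:admissible}
Let $N$ be a compact $7$-manifold with boundary. Let $\psi$ be a closed $3$-form and $\varphi$ a $\Gtwo$ form on $N$ which agree near $\bd N$. Then $N$ carries an admissible form equal to $\psi$ near $\bd N$.
\end{proposition}

\begin{proof}
Choose a Morse function $s$ on $N$. Near each interior critical point, deform $\varphi$ to have constant coefficients and add an exact form to $\psi$ so that $\psi=\varphi$. Thus $\psi=\varphi$ near a compact polyhedron $A$ that contains $\bd N$ and the critical points in its interior. Put $H=\ker ds$ on $N-A$.

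\emph{Definite restrictions.} Consider the open first order relation on $2$-forms $\beta$ which says that $(\psi+d\beta)|_H$ is definite. It is ample (compare \cite{May}). To see this, fix the restriction $\rho'$ of a $3$-form $\rho=\rho'+e\wedge\nu$ to a hyperplane $\ker e\subset H$. If some $\nu$ makes $\rho$ definite, then $\rho'=f\wedge\eta$, with $\eta$ non-degenerate on the $4$-plane $\ker e\cap\ker f$. In that case $\rho$ is definite exactly when $\nu$ and $\eta$ span a definite plane of $2$-forms on this $4$-plane. Since $\eta^\perp$ has signature $(2,3)$, these $\nu$ form a connected set whose convex hull is everything. In the direction of $ds$ the relation imposes no condition.

The form $\varphi$ provides a formal solution, holonomic near $A$. By Gromov's theorem, open ample relations satisfy the relative $h$-principle \cite[Chapter 18]{EM}. So we may assume that $\rho=\psi|_H$ is definite, without changing $\psi$ near $A$.

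Let $\omega_H$ be a Hermitian form for $I_\rho$. There is a function $\kappa\ge0$, vanishing near $A$, such that
\[
\varphi'=\psi+\kappa\,ds\wedge\omega_H
\]
is a $\Gtwo$ form. We measure lengths with $\varphi'$.

\emph{Separating the negative terms.} Fix finitely many local unitary frames covering the support of $\kappa$. Given $\delta>0$, a fine triangulation gives a partition of unity with eight members, each supported in a disjoint union of compact sets of diameter less than $\delta$. On each of these sets, one of our frames expresses $\omega_H$ as a sum of three forms $\frac i2\nu\wedge\bar\nu$. Hence
\[
\psi=\varphi'-\textstyle\sum_{j=1}^{24}\kappa_j\,ds\wedge\theta_j,\qquad 0\le\kappa_j\le\kappa .
\]
Choose $1$-periodic functions $0\le p_j\le25$ of mean value $1$ with disjoint supports. Let $P_j$ be periodic with $P_j'=1-p_j$. Adding $d\big(\frac1n\sum P_j(ns)\kappa_j\theta_j\big)$ to $\psi$, we obtain
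\[
\psi=\varphi'-\textstyle\sum_jp_j(ns)\,\kappa_j\,ds\wedge\theta_j+O(1/n).
\]
Now the negative terms are supported in disjoint compact sets of diameter less than $\delta$. Near each of these sets, \eqref{eq:mu} gives normal coordinates $w=(t,y)$ in which
\[
\psi=\varphi_1+\kappa'(w)\,dt_{123}+O(\delta)+O(1/n),\qquad0\le\kappa'\le\kappa_0 .
\]
The constant $\kappa_0$ and the constant in $O(\delta)$ are independent of $\delta$ and $n$.

\emph{Inserting the boxes.} Take $G$ from Lemma~\ref{lem:cell} for this $\kappa_0$. In each chart add to $\psi$ the derivative of $\ell\,\kappa'(w)\,G(w/\ell)$, where $\ell$ is small and only the coefficients of $G$ are rescaled. The result differs from $\varphi^{\kappa'(w)}(w/\ell)$ by an error that is arbitrarily small in $C^0$, if we choose $\delta$, then $n$, and then $\ell$.

Consider a rescaled box that meets the support of $\kappa'$, and let $w_0$ be its centre. On a slightly larger box, our form differs from $\varphi^{\kappa'(w_0)}(w/\ell)$ by a small closed form. By the Poincar\'e lemma, this has a primitive which is smaller by a factor $O(\ell)$. Cutting off the primitive at scale $\ell$, we make the two forms equal near the box, at the cost of another small error.

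The closed form so obtained is a $\Gtwo$ form outside the interiors of finitely many disjoint boxes. Inside each of them we use the admissible form of Lemma~\ref{lem:cell}.
\end{proof}

\section{Removing the defects}

In the next statement, the connected sum is formed in the interior with some diffeomorphism of $S^6$. This choice does not affect its piecewise linear (PL) type.

\begin{theorem}\label{th:extension}
Let $F$ be a compact connected $7$-manifold with boundary. Let $\psi$ be a closed $3$-form and $\varphi$ a $\Gtwo$ form on $F$ which agree near $\bd F$. Then $F\#W$ carries a closed $\Gtwo$ form equal to $\psi$ near $\bd F$.
\end{theorem}

\begin{proof}
\emph{Step 1.} Let $\Gamma_\infty$ be the bundle $Z$ of $(\xi_\infty,g_\infty)$ over $\{|y|\le2,\ r\le r_0\}$, with the core added over $|y|>1$. It is non-compact and carries the closed $\Gtwo$ form $\Phi_\infty$. By Lemma~\ref{lem:Gamma} its boundary is $S^6$.

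Remove a ball from $F$ to get $N$, and glue in $\Gamma_\infty$ with matching orientations. We have $H^3(S^6)=0$. Also, any two $\Gtwo$ forms near $S^6$ with the same orientation are homotopic, because $\pi_6(\R\mathrm P^7)=0$. So Proposition~\ref{prop:admissible} gives an admissible form on $N\cup\Gamma_\infty$ which equals $\Phi_\infty$ on $\Gamma_\infty$ and the given form near $\bd F$. Call it $\psi$ again. Let $P_1,\dots,P_n$ be the components of its degenerate locus, each with its chart.

\emph{Step 2: a connected core.} The $P_i$ have codimension $4$. Choose disjoint arcs, avoiding them, from the core of $\Gamma_\infty$ to the cores of the $n$ charts. Near their ends the arcs are radial segments in these cores.

Let $X$ be the flat $4$-manifold obtained by joining the ball $X_0=\{|y|<2\}$ to the $n$ core balls by thin tubes around straight segments. Let $y_i$ be the centre of the $i$-th core ball. Extend the functions $c|y|^2$ on the core balls, and the function $1$ on $\{1\le|y|<2\}$, to a function $\lambda$ which is positive along the tubes.

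The group $\Gtwo$ is transitive on $S^6$ with connected stabilizer. So, for suitable lengths of the segments, the given charts extend to charts along the arcs in which $\psi=\Psi_\lambda$ at the points of the arcs. The difference $\psi-\Psi_\lambda$ is closed and vanishes near the ends. The radial homotopy formula gives it a primitive which vanishes to second order along the arcs, and identically near the ends. Cutting off this primitive close to the arcs is a $C^0$-small change, after which $\psi=\Psi_\lambda$ near the arcs.

Shrinking the tubes, we have thus identified $\psi$, over $X\times(0,r_1)$, with $d(\tau-b_0\sigma)$ for the following data. Over $X_0$ they are $(\xi_\infty,g_\infty,b_\infty)$. Elsewhere they are standard, with $b_0=\frac13\lambda r^3$. These data are defined on all of $X\times(0,\infty)$, and $r\mapsto\delta r$ pulls $d(\tau-b_0\sigma)$ back to $\delta\,d(\tau-\delta^2b_0\sigma)$.

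\emph{Step 3: cutting the defects open.} We change these data over $X'\times(0,R')$, with $X'$ compact and $R'$ finite.

Choose a compactly supported vector field $v$ on $X$ with the following properties. It vanishes on $\{|y|\le\frac12\}\subset X_0$ and is a non-negative multiple of $y\bd_y$ on $X_0$. The backward orbit of each $y_i$ enters $\{|y|<1\}$. Take small discs $D_i\ni y_i$ all of whose points have this last property. For every $\e_1>0$, the backward flow of $k\,y\bd_y+\e_1v$ then carries the discs into $\{|y|<\frac12\}$ within some time $T(\e_1)$. Let $f\ge0$ be supported in $\bigcup D_i$ and equal to $1$ near the $y_i$.

Over $X_0$ use the data $(\xi_*,g_*,b_*)$ of Section~\ref{sec:model}. Elsewhere use the standard data with $\frac13(\lambda+f)r^3$. Call the resulting function $b_1$. Add to the vector field the term $\e_1\chi(r)v$. Here $0\le\chi\le1$, $\chi=1$ on $[Re^{-T},R]$, and $\chi$ is supported in $(Re^{-T-1},2R)$. Call the result $\xi$.

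Where $v\ne0$ and $r\ge R_0$ we have $\xi r=r$. There we identify $Q$ with the tangent bundle of the level sets of $r$ and keep the same metric, so that $Z$ does not change. The rate does not involve $\chi'$. By homogeneity in $r$, if $\e_1$ is small and then $R$ is large, the pair is still expanding and $\xi b_1>0$ away from $p$.

Follow backwards the orbits through $D_i\times\{2R\}$. They drift into $\{|y|<\frac12\}$. Then $y\to0$ and $r\to\infty$, because $h(0)<0$. For large $R$ they stay in $\{r>R_0\}$. Along them $\xi b_1\to\infty$ uniformly.

Put $q=9R^3$. Extend $f$ along these orbits as an invariant function, and cut it off far in the past, where $\xi b_1$ is large. We get a function $\tilde f$ with $\xi(b_1-q\tilde f)>0$ away from $p$. Define $b=b_1-q\tilde f$, except on $D_i\times[2R,\infty)$, where we set
\[
b=b_0+\chi_1(r)\,f\,\big(\tfrac13r^3-q\big).
\]
Here $\chi_1$ is non-increasing, equals $1$ near $2R$, and vanishes for $r\ge\frac52R$. On this set
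\[
\xi b=\lambda r^3+\chi_1fr^3+r\chi_1'f\,\big(\tfrac13r^3-q\big),
\]
and all three terms are non-negative. So $\xi b$ vanishes only where $y=y_i$ and $\chi_1=0$. Near such points
\[
|db|^2\le C\big(|y-y_i|^2+\chi_1+|\chi_1'|\big)\le C'\xi b .
\]

For small $\delta$, the form $\delta\,d(\tau-\delta^2b\sigma)$ is semi-positive over $X'\times(0,R']$, away from $p$, and it extends over the core. Near the core this follows from Lemma~\ref{lem:perturb}(a), since $b$ is there a positive function of $y$ times $r^3$. Near $p$ the form is a multiple of $\Phi_-$, and we resolve it by Proposition~\ref{prop:saddle}. On the compact remainder we use Lemma~\ref{lem:flow}.

Take $\delta R'<r_1$ and rescale by $r\mapsto\delta r$. The new form agrees with $\psi$ outside $X'\times(0,\delta R')$, so we can glue it in. This replaces $\Gamma_\infty$ by $\Gamma$, and gives a closed semi-positive form on $N\cup\Gamma=F\#W$. Its degenerate locus is contained in $\bigcup(P_i-B_i)$, where $B_i\subset P_i$ is a small open ball. At the degenerate points $V=TP_i$ as before.

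\emph{Step 4.} Orient $P_i$ as $V$. Since $P_i$ is connected, it has a $2$-form $\nu_i$ with $d\nu_i>0$ on $P_i-B_i$. Extend $\nu_i$ to a form supported near $P_i$. By Lemma~\ref{lem:perturb}(a), adding a small positive multiple of $\sum d\nu_i$ gives a closed $\Gtwo$ form.
\end{proof}

\section{Resolving the singular locus}

Let $(\hM,\widehat\varphi)$ be a compact connected orbifold with a closed $\Gtwo$ form and singular locus $S\ne\emptyset$. The fixed space of a non-trivial subgroup of $\Gtwo$ is a proper subspace of $\R^7$ closed under the cross product. So the strata of $S$ have dimension $0$, $1$ or $3$, and those of dimension $3$ are oriented by $\widehat\varphi$. The manifold $\hM-S$ has the spin structure defined by $\widehat\varphi$.

We use some classical facts. The spin bordism groups $\Omega^{\mathrm{spin}}_n$ vanish for $n=3,5,6$, and one sixteenth of the signature identifies $\Omega^{\mathrm{spin}}_4$ with $\Z$. The groups $\Gamma_n$ of twisted spheres vanish for $n\le6$. By Munkres' obstruction theory \cite{Mu1,Mu2} this has three consequences.
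\begin{itemize}
\item PL manifolds of dimension at most $6$ have essentially unique smoothings.
\item A smoothing of a PL $7$-manifold, given near a closed subpolyhedron, extends to the whole manifold.
\item A piecewise smooth homeomorphism of smooth $7$-manifolds can be approximated, as finely as we wish, by diffeomorphisms if a class in the locally finite group $H_0^{\mathrm{lf}}(\,\cdot\,;\Gamma_7)$ vanishes. This holds also in relative form.
\end{itemize}

\begin{lemma}\label{lem:PL}
There are a closed spin PL $7$-manifold $M_1$ and a continuous map $\pi\colon M_1\to\hM$, inducing an isomorphism on $\pi_1$, with the following properties. The set $E=\pi^{-1}(S)$ is nowhere dense, and $\pi\colon M_1-E\to\hM-S$ is a PL homeomorphism preserving the spin structures. The same holds after taking connected sums with simply connected closed spin manifolds at points of $E$ that lie over vertices.
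\end{lemma}

\begin{proof}
Choose a smooth triangulation of $\hM$, compatible with the strata, in which $S$ is a full subcomplex. We remove the simplices of $S$ from the singular set one at a time, in order of decreasing dimension.

Let $\Delta$ be a simplex of top dimension $k$ in the current singular set. Its link $L$ is a closed connected spin PL manifold of dimension $6-k$. Its star is the join $\Delta*L=\bd\Delta*CL$, where $CL$ is the cone on $L$. Suppose that $L$ bounds a spin manifold $F_\Delta$. By surgery we may take $F_\Delta$ simply connected. Triangulate it with $L$ as a full subcomplex, and replace the star by $\bd\Delta*F_\Delta$.

The new polyhedron is a spin manifold away from the remaining simplices of $S$, which still form a full subcomplex. Collapsing a spine of $F_\Delta$ to a point gives a map $F_\Delta\to CL$. Its join with the identity maps the new polyhedron to the old one. The preimage of $\Delta$ is nowhere dense, and on its complement the map is a piecewise smooth homeomorphism. By Whitehead's approximation theorem we may make it PL there, keeping the continuous extension. Both stars are simply connected, and they are attached along the connected set $\bd\Delta*L$. So $\pi_1$ is unchanged, by van Kampen's theorem.

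For $k=3,1,0$ the filling exists, since the bordism group vanishes. For $k=2$ we must choose the fillings of the first step with care. A $2$-simplex of $S$ lies in a $3$-dimensional stratum, and it is a face of exactly two $3$-simplices $\Delta,\Delta'$ of that stratum. Its original link is the suspension of a spherical space form. After the first step, the neighbourhoods of the two suspension points have been replaced by $F_\Delta$ and $F_{\Delta'}$. If we orient the fillings by means of the orientation of the stratum, the new link has signature
\[
\pm\big(\operatorname{sign}F_\Delta-\operatorname{sign}F_{\Delta'}\big).
\]
By Rokhlin's theorem, $\operatorname{sign}F_\Delta$ is therefore constant modulo $16$ on each connected stratum. Adding $K3$ surfaces with either orientation, we make it constant. Then all links of $2$-simplices have signature zero, so they bound.

The last assertion holds because the fillings at the vertices are arbitrary simply connected spin fillings.
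\end{proof}

\begin{theorem}\label{th:resolution}
Every compact connected orbifold $\hM$ with a closed $\Gtwo$ form $\widehat\varphi$ has a closed $\Gtwo$ resolution $\pi\colon\tM\to\hM$ with $\tM$ compact. Given a neighbourhood $U$ of the singular locus, we may arrange that $\widetilde\varphi=\pi^*\widehat\varphi$ outside $\pi^{-1}(U)$. The map $\pi$ induces an isomorphism on fundamental groups, and so $b_1(\tM)=b_1(\hM)$.
\end{theorem}

\begin{proof}
We may assume that $S\neq\emptyset$. Shrink $U$ to a compact neighbourhood of $S$ with smooth boundary, each component of which contains one component of $S$. Take $M_1$ from Lemma~\ref{lem:PL}. The smooth structure of $\hM$ near the closure of $\hM-U$ extends to $M_1$. Put $F=\pi^{-1}(U)$.

The class $\pi^*[\widehat\varphi]\in H^3(M_1;\R)$ has a closed representative $\psi$ which equals $\widehat\varphi$ near the closure of $M_1-F$. The spin structure defined by $\widehat\varphi$ near $\bd F$ extends over $F$. A $\Gtwo$-structure amounts to a metric together with a unit section of the spinor bundle, which has rank $8>\dim F$. So $\widehat\varphi$ extends from a neighbourhood of $\bd F$ to a $\Gtwo$ form on $F$.

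Apply Theorem~\ref{th:extension} to each component of $F$. We get a compact smooth manifold $\tM$ with a closed $\Gtwo$ form which equals $\widehat\varphi$ outside these components. As a PL manifold, $\tM$ is obtained from $M_1$ by one connected sum with $W$ in each of them. Up to a PL homeomorphism that is the identity outside $F$, we may form these sums over vertices of $S$. So Lemma~\ref{lem:PL} gives a map $\pi\colon\tM\to\hM$ with all the required properties, except that $\tM-E\to\hM-S$ is only piecewise smooth over $U$.

Each component of $U-S$ is non-compact, with an end at $S$. Hence Munkres' obstruction vanishes relative to the complement of $U$. We replace $\pi$ on $\tM-E$ by a diffeomorphism, unchanged outside $U$, whose distance from $\pi$ tends to zero at $E$. It extends continuously by $\pi|_E$. The new map is close to the old one, hence homotopic to it, and it satisfies Definition~\ref{def:resolution}.
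\end{proof}

\section{Topology of the constructed manifolds}

If we only ask to replace a neighbourhood of the singular locus, we can control the real homotopy type.

\begin{theorem}\label{th:formal}
Let $\hM$ be as in Theorem~\ref{th:resolution}, and let $U$ be a non-empty connected open set containing its singular locus. There are a compact smooth manifold $M_0$ and a map $f\colon M_0\to\hM$ such that:
\begin{enumerate}
\item $f$ is a diffeomorphism over $\hM-U$, and induces isomorphisms on $\pi_1$ and on real cohomology;
\item $M'=M_0\#W$ has a closed $\Gtwo$ form equal to $\widehat\varphi$ over $\hM-U$.
\end{enumerate}
In particular, $M'$ has the same $\pi_1$, $b_1$ and $b_2$ as $\hM$, and $b_3(M')=b_3(\hM)+1$. If $\hM$ is formal, then so is $M'$.
\end{theorem}

\begin{proof}
Shrink $U$ to a compact connected neighbourhood of $S$ with smooth boundary. Let $f\colon F\to U$ be the restriction of $\pi\colon M_1\to\hM$, with $F$ smoothed as before. Since $B\mathrm{Spin}$ is $3$-connected, spin surgeries in the interior of $F$ below the middle dimension make $f$ $3$-connected \cite[Theorem 1.2]{Wall}.

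The oriented orbifold $U$ satisfies Poincar\'e--Lefschetz duality over $\Q$, and $f$ has degree one and is a diffeomorphism on the boundary. So $f_*$ is onto in rational homology, and the intersection form pairs its kernels $K_i$ and $K_{7-i}$ perfectly. Thus only $K_3$ and $K_4$ can be non-zero.

By the relative Hurewicz theorem, $K_3$ has a basis of spheres that are null-homotopic in $U$. They can be embedded disjointly, and their normal bundles are trivial. They have dual classes in $K_4$. Surgery on them therefore lowers $b_3$ and $b_4$ by $\dim K_3$. It keeps the other Betti numbers, the fundamental group and the spin structure, and $f$ extends over the result. Now $f_*$ is a surjection between rational homology groups of equal dimensions, hence an isomorphism.

Gluing back $\hM-U$ gives $M_0$. Part (1) follows from the theorems of van Kampen and Mayer--Vietoris. Part (2) follows from Theorem~\ref{th:extension}, exactly as in the proof of Theorem~\ref{th:resolution}.

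The manifold $W$ is $2$-connected and has the cohomology of $S^3\times S^4$, so it is formal. By (1), $M_0$ and $\hM$ have the same minimal model. Finally, a connected sum of formal manifolds is formal \cite{FM}.
\end{proof}

\begin{proposition}\label{prop:notorfree}
Assume that $S\ne\emptyset$. If $\pi_1(\hM)$ is infinite, the manifolds $\tM$ and $M'$ admit no torsion-free $\Gtwo$-structure. If $\pi_1(\hM)$ is finite, the resolution in Theorem~\ref{th:resolution} can be chosen to admit none.
\end{proposition}

\begin{proof}
A torsion-free $\Gtwo$-structure has a Ricci-flat metric. By \cite{CG}, the universal cover is then the product of a Euclidean space and a compact manifold, so its homology is finitely generated. If $\pi_1$ is infinite, the universal cover of $\tM$ or $M'$ contains infinitely many summands $W$, which is a contradiction.

If $\pi_1$ is finite, add a summand $S^2\times S^5$ at a vertex in Lemma~\ref{lem:PL}. Then $\tM$ has a non-zero class $a\in H^2(\tM;\R)$ with $a^2=0$. But a torsion-free form $\phi$ on a compact manifold with finite fundamental group satisfies $\int a^2\cup[\phi]<0$ for every $a\ne0$ \cite[Chapter 10]{Joyce}.
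\end{proof}

The orbifold constructed in \cite{FFKM} is formal, with $\pi_1=\Z$ and $(b_1,b_2,b_3)=(1,2,8)$. The last two results therefore give the following.

\begin{corollary}\label{cor:example}
The singular locus of the orbifold of \cite{FFKM} has a neighbourhood that can be replaced so as to give a compact formal manifold with a closed $\Gtwo$ form, with $\pi_1=\Z$ and $(b_1,b_2,b_3)=(1,2,9)$, and with no torsion-free $\Gtwo$-structure.
\end{corollary}

\end{document}
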